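\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cm}{\mathcal{M}}
\newcommand{\cj}{\mathcal{J}}
\newcommand{\ct}{\mathcal{T}}
\newcommand{\cn}{\mathcal{N}}
\newcommand{\gc}{\gamma_{\rm c}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Type II singularities]{Type II singularities for the fractional mean curvature flow at Simons cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  For every order $s\in(0,1)$ and all large $m$, we construct smooth solutions of the fractional mean curvature flow in $\R^{2m}$ which develop an isolated Type II singularity modeled on the Simons cone. Infinitely many blow-up rates occur, and for all but finitely many of them the fractional mean curvature stays bounded.
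\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main result}

We study the motion of a set $E\subset\R^N$ by its fractional mean curvature
\[
  H_s[E](z):=\mathrm{p.v.}\int_{\R^N}(\one_{E^c}-\one_E)(z')\,K(z-z')\,dz',\quad z\in\partial E.
\]
Here $s\in(0,1)$ and $K(z):=\pi^{-N/2}\Gamma(\frac{N+s}2)|z|^{-N-s}$; the prefactor only fixes the unit of time. Smooth open sets $E_t$ evolve by the \emph{fractional mean curvature flow} if their outer normal velocity is
\begin{align}
  \label{eq:flow}
  V=-H_s[E_t].
\end{align}
This is the gradient flow of the fractional perimeter $P$ of Caffarelli, Roquejoffre, and Savin \cite{CRS}. See \cite{Imbert,CMP} for weak solutions and \cite{JL} for short time existence of smooth ones. A singularity at $t=0$ is of \emph{Type II} if $|t|^{1/(1+s)}\sup|A|$ is unbounded as $t\nearrow0$, where $A$ is the second fundamental form.

Known singularities of \eqref{eq:flow} include the neckpinches of Cinti, Sinestrari, and Valdinoci \cite{CSV} and the self-shrinkers of Cesaroni and Novaga \cite{CN}. No analog of Huisken's monotonicity formula is available, so that information on singularities comes largely from examples. Our main result, Theorem~\ref{main} below, shows that a stationary cone can be a singularity model, and that a bound on $H_s$ does not prevent a singularity.

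To formulate it, let $N=2m$ with $m\geq4$, write $z=(x,y)\in\R^m\times\R^m$, and let
\[
  Q(z):=|x|^2-|y|^2,\qquad C:=\{Q>0\}.
\]
Exchanging $x$ and $y$ shows that $H_s[C]=0$ on the Simons cone $\partial C\setminus\{0\}$. Del Pino and Wei \cite{dPW2} recently proved that $C\subset\R^8$ minimizes $P$ for all $s$; see also Novaga and Paolini \cite{NP} for $s$ close to $1$, and \cite{DdPW,Pal} for Lawson cones. We will use a quantitative form of minimality. We call $C$ \emph{strictly minimizing} if there is $c>0$ such that
\begin{align}
  \label{eq:sm}
  P(C\setminus D)-P(C)\geq c\int_D\frac{Q(z)}{|z|^{2+s}}\,dz
  \quad\text{for all bounded measurable } D\subset C.
\end{align}
The Jacobi operator of $\partial C$ is a homogeneous nonlocal operator with an attractive Hardy potential. Under \eqref{eq:sm} there is a unique
\[
  \gamma\in(1,\gc),\qquad \gc:=\frac{N-2-s}{2},
\]
for which $|z|^{-\gamma}$ is a Jacobi field (Lemma~\ref{symbol}). Moreover, $C$ is foliated by the dilates of a smooth hypersurface with $H_s=0$, which we call the \emph{leaf} (Proposition~\ref{leaf}).

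\begin{theorem}
  \label{main}
  Let $s\in(0,1)$. There is $m_0\in\N$ such that \eqref{eq:sm} holds for all $m\geq m_0$. Let $m\geq m_0$, or let $m\geq4$ be any other integer for which \eqref{eq:sm} holds. Then for every integer $k>(1+\gamma)/(1+s)$ there is a smooth function $h:\R^m\times[-\frac12,0)\to(0,\infty)$, radial in $y$, such that $E_t=\{|x|>h(y,t)\}$ solves \eqref{eq:flow} and has the following properties.
  \\
  \textup{(1)} We have $|A|(z)\lesssim1+|z|^{-1}$ and
  \[
    \sup_{\partial E_t}|A|\sim h(0,t)^{-1}\sim|t|^{-\frac k{1+\gamma}}.
  \]
  Thus an isolated Type II singularity forms at $z=0$, $t=0$.
  \\
  \textup{(2)} We have
  \[
    |t|^{\frac{k}{1+\gamma}-1}\lesssim\sup_{\partial E_t}|H_s|\lesssim1+|t|^{\frac{k}{1+\gamma}-1}.
  \]
  Thus $H_s$ stays bounded if and only if $k\geq1+\gamma$.
  \\
  \textup{(3)} For some $\mu>1$,
  \[
    \big|h(y,t)-|y|\big|\lesssim\big(|t|^{\frac k{1+\gamma}}+|y|^\mu\big)\wedge|y|^{-\gamma}.
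  \]
  Thus $\lambda^{-1}E_{\lambda^{1+s}t}\to C$ as $\lambda\to0$, for each $t<0$.
  \\
  \textup{(4)} As $t\nearrow0$, the hypersurfaces $h(0,t)^{-1}\partial E_t$ converge locally in $C^1$ to a dilate of the leaf.
\end{theorem}

Here and below, $a\lesssim b$ stands for $a\leq cb$ with a constant $c$ that does not depend on the space and time variables, and $a\sim b$ stands for $a\lesssim b\lesssim a$. We write $\wedge$ for the minimum and $\vee$ for the maximum.

\begin{remark}
  Our $m_0$ depends on $s$, and we have not tried to verify \eqref{eq:sm} down to $m=4$. The dimension is restricted only through \eqref{eq:sm}. The hypersurfaces $\partial E_t$ are complete and asymptotically conical; we do not construct compact examples.
\end{remark}

\subsection*{Implications of Theorem~\ref{main}}

The \emph{extension problem} for a curvature flow asks whether a smooth solution can be continued as long as its velocity is bounded. Theorem~\ref{main} answers this in the negative for \eqref{eq:flow}, for every $s\in(0,1)$. By taking products with Euclidean spaces, we get counterexamples in all dimensions $N\geq2m_0$.

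The closest earlier results concern the classical flow, which corresponds to $s=1$. There, Vel\'azquez \cite{Vel} constructed Type II singularities modeled on Simons cones, Guo and \v{S}e\v{s}um \cite{GS} analyzed their blow-up limits, and Stolarski \cite{Sto} proved that some of them have bounded mean curvature. See \cite{Liu} for compact examples and \cite{Huang} for other cones. We are not aware of an earlier construction of such singularities for any $s<1$.

Vel\'azquez expands the solution in eigenfunctions of the linearized equation in self-similar variables. For $s<1$, the $k$-th eigenfunction would grow like $|z|^{k(1+s)-\gamma}$, whereas the Jacobi operator only acts on functions that grow more slowly than $|z|^{1+s}$. This excludes every $k\geq1+\gamma$. We therefore use no eigenfunctions. A solution of the linearized flow on the cone behaves like $a(t)|z|^{-\gamma}$ at the vertex. We bound its time derivatives by the maximum principle, prescribe the Taylor polynomial of $a$ at $t=0$, and recover the behavior in space from elliptic estimates. The last step works because the Mellin symbol of the Jacobi operator has only real zeros. We then glue in a shrinking leaf. The splitting into an inner and an outer problem follows a scheme that is familiar from other parabolic equations, see, e.g., \cite{DdPW2}.

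\subsection*{Organization and notation}

In Section~\ref{s:framework}, we write \eqref{eq:flow} as a scalar equation and state the basic estimates for it, whose proofs are in Appendix~\ref{a:aux}. Section~\ref{s:cone} treats the cone and the leaf. Section~\ref{s:linear} contains the main technical result, Theorem~\ref{inverse}, which gives an approximate inverse for the linearized flow on a shrinking leaf. We deduce Theorem~\ref{main} in Section~\ref{s:proof}.

Throughout, $r:=|y|$, $\sigma:=1+s$, and $\alpha\in(0,1-s)$ is fixed. We fix a smooth function $0\leq\chi\leq1$ with $\chi(r)=0$ for $r\leq1$ and $\chi(r)=1$ for $r\geq2$, and let $\chi_R:=\chi(r/R)$. \emph{Invariant} means invariant under $O(m)\times O(m)$.

\section{The framework}
\label{s:framework}

\subsection{Preliminaries}

Let $I(D,D'):=\int_D\int_{D'}K(z-z')\,dz'dz$. The fractional perimeter of $E$ in a ball $B$ is $I(E\cap B,E^c)+I(E\setminus B,B\setminus E)$. If $E\triangle F$ is bounded, $P(E)-P(F)$ denotes the difference of the perimeters in any ball containing $E\triangle F$. We have the submodularity $P(E\cap F)+P(E\cup F)\leq P(E)+P(F)$ in every ball.

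We use the following facts from \cite{CRS}. Minimizers with given exterior data exist and satisfy uniform two-sided density estimates. Sequences of minimizers subconverge to minimizers, with local Hausdorff convergence of the boundaries. Blow-ups at boundary points are minimizing cones, and $E\times\R$ is minimizing if and only if $E$ is. Minimizing cones in $\R^2$ are half-planes \cite{SV}. If a minimizer has a flat tangent cone or a tangent ball at a boundary point, then it is smooth nearby and $H_s=0$ there; convergence of minimizers is smooth near the smooth points of the limit \cite{CRS,BFV}.

Under a smooth deformation with outer normal velocity $V$, the derivative of $P$ is $\int_{\partial E}H_sV$ and that of $H_s$ is $-2\cj V$, where
\[
  \cj\varphi(z):=\mathrm{p.v.}\int_{\partial E}\big(\varphi(z')-\nu(z)\cdot\nu(z')\,\varphi(z)\big)K(z-z')\,d\mathcal H^{N-1}(z')
\]
is the Jacobi operator and $\nu$ is the outer normal; see \cite{DdPW,FFMMM}.

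\subsection{The equation for the profile}

For $h:\R^m\to[0,\infty)$ let $E_h:=\{|x|>h(y)\}$. Then \eqref{eq:flow} reads
\begin{align}
  \label{eq:profile}
  \partial_th=\cm(h):=\sqrt{1+|\nabla h|^2}\,H_s[E_h].
\end{align}
If $\phi\geq0$ and $\phi(y)=0$, then $D\cm(h)\phi(y)$ is the integral of $\phi$ against a positive kernel. This is the source of all maximum principles below.

Given $\ell\geq0$, we let $\varrho:=r+\ell$ and use the local norms
\[
  [\phi]_\kappa(y):=\|\phi(y+\varrho(y)\,\cdot)\|_{C^\kappa(B_{1/8})},\qquad[\phi]:=[\phi]_{\sigma+\alpha}.
\]
They never include time derivatives. We call $h$ \emph{regular at $y$} if $0\leq h\lesssim\varrho$ on $\R^m$, and $h\gtrsim\varrho$ and $[h]\lesssim\varrho$ on $B(y):=B(y,\varrho(y)/4)$. With $\varrho':=\varrho(y')$, the nonlocal tails are measured by
\[
  \ct\omega(y):=\varrho^s\int_{\R^m}\frac{\omega(y')\,\varrho'^m}{(\varrho+\varrho')^{N+s}}\,dy'.
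\]
A weight $\omega>0$ is \emph{tame} if $\omega(y')\lesssim\omega(y)\big((\varrho'/\varrho)^{s'}\vee(\varrho/\varrho')^{N'}\big)$ for some $0\leq s'<s$ and $0\leq N'<N$. In this case $\ct\omega\lesssim\omega$.

\begin{lemma}
  \label{multi}
  Let $h$ be regular at $y$. For $i=1,\dots,n$, let $|\phi_i|\leq\varrho\omega_i$ on $\R^m$ and $[\phi_i]\lesssim\varrho\,\omega_i(y)$ on $B(y)$. Then, at $y$,
  \[
    \big[D^n\cm(h)(\phi_1,\dots,\phi_n)\big]_\alpha\lesssim\varrho^{-s}\sum_{J\subset\{1,\dots,n\}}\ct\Big(\prod_{i\in J}\omega_i\Big)\prod_{i\notin J}\omega_i.
  \]
\end{lemma}

\begin{lemma}
  \label{schauder}
  Let $\omega$ be tame. Suppose that, uniformly for $t_0-\varrho(y)^\sigma\leq t\leq t_0$, the function $h(\cdot,t)$ is regular at $y$, $|\phi|\leq\varrho\omega$ on $\R^m$, and $\partial_t\phi=D\cm(h)\phi+f$ with $[f]_\alpha\leq\varrho^{-s}\omega$ on $B(y)$. Then $[\phi](y,t_0)\lesssim\varrho\,\omega(y)$.
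\end{lemma}

\section{The cone and the leaf}
\label{s:cone}

\subsection{Strict minimality}

For $z\in C$, let $H(z):=H_s[\{Q>Q(z)\}](z)$ be the curvature of the hyperboloid through $z$. We compute it from
\[
  K(z)=\int_0^\infty(\pi t)^{-N/2}e^{-|z|^2/t}\,t^{-1-s/2}\,dt.
\]
Let $G\in\R^N$ have independent centered Gaussian coordinates of variance $t/2$. For $\xi\in\R$,
\[
  \mathbb E\,e^{i\xi(Q(z+G)-Q(z))/t}=(1+\xi^2)^{-m/2}\exp\Big(-\frac{\xi^2(|z|^2+i\xi Q(z))}{t(1+\xi^2)}\Big).
\]
We insert this in $\sgn u=\frac2\pi\int_0^\infty\sin(\xi u)\,d\xi/\xi$ and integrate in $t$. The resulting double integral is absolutely convergent, and is bounded by a multiple of $Q(z)|z|^{-2-s}$. We get
\begin{align}
  \label{eq:hyp}
  H(z)=\frac{2\Gamma(s/2)}{\pi}\int_0^\infty(1+\xi^2)^{\frac{s-m}2}\,\im\big(|z|^2-i\xi Q(z)\big)^{-s/2}\,\frac{d\xi}{\xi^{1+s}}.
\end{align}
In particular, $0<H(z)\leq c_sQ(z)|z|^{-2-s}$, with $c_s$ independent of $m\geq4$.

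We use the hyperboloids as a calibration, in the manner of Cabr\'e \cite{Cabre}. Write $Q=Q(z)$ and $Q'=Q(z')$. For bounded $D\subset C$, antisymmetry gives $\int_DH=\int_D\int_{D^c}\sgn(Q-Q')K$ when $K$ is truncated to $t>t_0$. Letting $t_0\to0$, we obtain
\begin{align}
  \label{eq:excess}
  P(C\setminus D)-P(C)&=I(D,C\setminus D)-I(D,C^c)\\
  &=2\int_D\int_{C\setminus D}\one_{Q'<Q}\,K-\int_DH.\notag
\end{align}
The same identity shows that
\begin{align}
  \label{eq:outward}
  P(\{Q>1\}\cup D)-P(\{Q>1\})\geq\int_DH\geq0\quad\text{for bounded }D\subset\{0<Q\leq1\}.
\end{align}

\begin{proposition}
  \label{strict}
  For every $s\in(0,1)$, \eqref{eq:sm} holds if $m$ is large.
\end{proposition}

\begin{proof}
  Let $\mathcal W$ be the set of pairs $(z,z')$ with $0<Q/2<Q'<Q$ and $5|z|<|z'|<10|z|$. The double integral in the second line of \eqref{eq:excess} is at least
  \[
    \iint_{\mathcal W}\big(\one_D(z)-\one_D(z')\big)K=\int_D(J_+-J_-),
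  \]
  where $J_+(z):=\int\one_{\mathcal W}(z,z')K\,dz'$ and $J_-(z):=\int\one_{\mathcal W}(z',z)K\,dz'$. By homogeneity and the bound on $H$, it suffices to show that $J_+\gtrsim m^{s/2}Q$ and $J_-\lesssim Q$ for $|z|=1$, uniformly in large $m$.

  Let $x=|x|e_1$, so that $|x|^2\geq1/2$, and let $40\leq mt\leq60$. Then
  \[
    Q(z+G)-Q=2|x|G_1+G_1^2+\Xi,\qquad|z+G|^2=1+mt+2|x|G_1+G_1^2+\Xi',
  \]
  where $\Xi,\Xi'$ are independent of $G_1$ and have second moments $O(1/m)$. With probability at least $1/2$, both are $O(m^{-1/2})$. In this event, $(z,z+G)\in\mathcal W$ for all $G_1$ in an interval of length $\gtrsim Q\wedge m^{-1/2}$, on which the density of $G_1$ is $\gtrsim m^{1/2}$. So $\mathbb P((z,z+G)\in\mathcal W)\gtrsim Q$, and integration in $t$ gives the bound for $J_+$.

  In $J_-$ we have $|z'|<1/5$, so $K\leq\pi^{-m}\Gamma(m+1)(5/4)^{2m+1}$. In the variables $U=|x'|^2$ and $U'=|y'|^2$, the volume element is $\pi^m\Gamma(m/2)^{-2}(UU')^{m/2-1}dU\,dU'$. Here $UU'\leq50^{-2}$, and the domain of integration has area at most $Q$. Hence $J_-\lesssim m^216^{-m}Q$.
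\end{proof}

From now on we assume \eqref{eq:sm}. By the symmetry between $x$ and $y$, adding a bounded set to $C$ does not decrease $P$ either, so $C$ is a minimizer by submodularity.

\subsection{The Jacobi operator of the cone}

In this subsection $\ell=0$ and all functions are radial. Let $h_0(y):=r$ and $L_0:=D\cm(h_0)$, which equals $2\cj$ on the cone. Let $\theta:=(N+s)/2$, let $\Omega:=\partial C\cap\mathbb S^{N-1}$, and put
\[
  \kappa(\tau):=\iint_{\Omega\times\Omega}(2\cosh\tau-2\,\vartheta\cdot\vartheta')^{-\theta}\,d\vartheta\,d\vartheta'.
\]
Then $\kappa(\tau)\sim\tau^{-2-s}$ for $0<\tau\leq1$ and $\kappa(\tau)\sim e^{-\theta\tau}$ for $\tau\geq1$. In polar coordinates we find $L_0r^\zeta=\Phi(\zeta)r^{\zeta-\sigma}$ for $1-N<\re\zeta<\sigma$, where, for some $c>0$,
\begin{align}
  \label{eq:phi}
  \Phi(\zeta)=\Phi(-\gc)+c\int_0^\infty\big(\cosh((\zeta+\gc)\tau)-1\big)\kappa(\tau)\,d\tau.
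\end{align}

\begin{lemma}
  \label{symbol}
  There is $\gamma\in(1,\gc)$ such that, with $\gamma^*:=2\gc-\gamma$, we have $\Phi<0$ on $\mathcal I_-:=(-\gamma^*,-\gamma)$ and $\Phi>0$ on $\mathcal I_+:=(-\gamma,\sigma)$. The only zero of $\Phi$ with $-\gamma^*<\re\zeta<\sigma$ is the simple zero $-\gamma$.
\end{lemma}

\begin{proof}
  On the real axis, $\Phi$ is strictly convex and symmetric about $-\gc$. Apply \eqref{eq:sm} to $C\setminus D=E_{r+\eta\varphi}$, with $0\leq\varphi\in C_c^\infty(\R^m\setminus\{0\})$ and $\eta\searrow0$. This gives $-\int\varphi L_0\varphi\,r^{m-1}dy\gtrsim\int\varphi^2r^{m-1-\sigma}dy$. Taking $\varphi$ to be $r^{-\gc}$ times a slowly varying cutoff in $\log r$, we get $\Phi(-\gc)<0$. The hyperboloid $\{Q=\eta\}$ has the profile $\sqrt{r^2+\eta}$, so differentiating \eqref{eq:hyp} at $Q=0$ gives $\Phi(-1)>0$. This defines $\gamma$ and proves the claims about real $\zeta$.

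  Let $\zeta=\beta-\gc+i\xi$ with $|\beta|<\theta$ and $\xi>0$. If $\beta=0$, then $\Phi(\zeta)<\Phi(-\gc)<0$. By symmetry, it remains to consider $\beta>0$. Then
  \[
    \im\Phi(\zeta)=c\int_0^\infty\kappa(\tau)\sinh(\beta\tau)\sin(\xi\tau)\,d\tau,
  \]
  which is positive if $\kappa(\tau)\sinh(\beta\tau)$ is strictly decreasing. To see that it is, let $u=e^{-\tau}$ and use the classical Gegenbauer expansion
  \[
    (1-2uv+u^2)^{-\theta}=\sum_{j\geq0}\frac{(\theta)_j}{(m-1)_j}\,u^j\,{}_2F_1\big(m+j+\tfrac s2,1+\tfrac s2;m+j;u^2\big)\,C_j^{m-1}(v).
  \]
  The Taylor coefficients of each ${}_2F_1$ form an increasing sequence. By the addition theorem, $C_j^{m-1}(\vartheta\cdot\vartheta')$ is positive definite on $\mathbb S^{N-1}$, so its integral over $\Omega\times\Omega$ is non-negative. Hence $(1-u^2)e^{\theta\tau}\kappa(\tau)$ is a power series in $u$ with non-negative coefficients. Finally,
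  \[
    2\kappa(\tau)\sinh(\beta\tau)=(1-u^2)e^{\theta\tau}\kappa(\tau)\cdot\frac{1-u^{2\theta}}{1-u^2}\cdot\frac{\sinh(\beta\tau)}{\sinh(\theta\tau)},
  \]
  and all three factors decrease in $\tau$, the last one strictly.
\end{proof}

\begin{lemma}
  \label{mellin}
  \textup{(1)} There are integral operators $G_\pm$ such that, for every $\zeta\in\mathcal I_\pm$, the operator $L_0$ is an isomorphism from $\{u:[u]\lesssim r^\zeta\}$ onto $\{f:[f]_\alpha\lesssim r^{\zeta-\sigma}\}$ with inverse $G_\pm$. If $f$ satisfies such bounds for one $\zeta\in\mathcal I_-$ and one $\zeta\in\mathcal I_+$, then $(G_+-G_-)f$ is a multiple of $r^{-\gamma}$.
  \\
  \textup{(2)} If $L_0u=0$ and $[u]\lesssim r^{\zeta_-}+r^{\zeta_+}$ with $\zeta_\pm\in\mathcal I_\pm$, then $u$ is a multiple of $r^{-\gamma}$.
\end{lemma}

\begin{proof}
  (1) By \eqref{eq:phi} and Lemma~\ref{symbol}, $|\Phi(\zeta+i\xi)|\gtrsim1+|\xi|^\sigma$, locally uniformly in $\zeta\in\mathcal I_\pm$. Since $\sigma>1$, the integral
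  \[
    \mathcal G_\pm(\rho):=\frac1{2\pi}\int_\R\frac{\rho^{\zeta+i\xi}}{\Phi(\zeta+i\xi)}\,d\xi
  \]
  converges absolutely. It does not depend on $\zeta\in\mathcal I_\pm$, so it is $O(\rho^\zeta)$ for each such $\zeta$. As the intervals are open, $G_\pm f(r):=\int_0^\infty\mathcal G_\pm(r/\rho)\rho^{\sigma-1}f(\rho)\,d\rho$ maps $O(r^{\zeta-\sigma})$ to $O(r^\zeta)$. It inverts $L_0$ on test functions by Mellin inversion. The general case follows by truncation, mollification in $\log r$, and Lemma~\ref{schauder}. By the residue theorem, $\mathcal G_+-\mathcal G_-=\rho^{-\gamma}/\Phi'(-\gamma)$.

  (2) The function $f:=L_0(\chi u)=-L_0((1-\chi)u)$ satisfies both bounds. Thus $\chi u=G_+f$ and $(1-\chi)u=-G_-f$.
\end{proof}

\subsection{The leaf}

The following is a nonlocal version of the foliation of Bombieri, De Giorgi, and Giusti \cite{BDG} and Hardt and Simon \cite{HS}. For $s$ close to $1$, such hypersurfaces appear in \cite{dPW1}. We give a proof since we need the exact rate of approach to the cone. In this subsection $\varrho=r+1$.

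\begin{proposition}
  \label{leaf}
  There is a smooth radial function $h_1>r$ on $\R^m$ such that $\cm(h_1)=0$ and $Z:=h_1-r\partial_rh_1>0$. Moreover, for some $\delta_0>0$ and all $i\geq0$,
  \begin{align}
    \label{eq:leaf}
    \big|(r\partial_r)^i(h_1-r-r^{-\gamma})\big|\lesssim r^{-\gamma-\delta_0},\quad r\geq1.
  \end{align}
\end{proposition}

\begin{proof}
  \emph{Step 1: Construction.} Let $F_R$ be the smallest minimizer in $B_R$ with exterior data $\{Q>1\}$. It exists by submodularity, and it is invariant. Submodularity also shows that $F_R\subset E$ whenever $F_R\setminus E$ lies in $B_R$ and $P(E\cup F_R)\geq P(E)$. We apply this first to $E=C$, then to $E=\{Q>1\}$ using \eqref{eq:outward}, and then to $E=\lambda^{-1}F_R$ with $\lambda>1$. We get $\lambda F_R\subset F_R\subset\{Q>1\}$.

  By \eqref{eq:sm}, $R^{-1}F_R\to C$ as $R\to\infty$. Hence $1\leq d_R:=\dist(0,F_R)=o(R)$. A subsequence of $d_R^{-1}F_R$ converges to an invariant global minimizer $F\subset C$ with $\dist(0,F)=1$ and $\lambda F\subset F$ for $\lambda>1$.

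  \emph{Step 2: Smoothness and blow-down.} At a boundary point with $y\neq0$, every tangent cone is invariant under translations in $N-2$ directions, so it is flat. At a boundary point $(x,0)$, a tangent cone is monotone in the direction of $x$. By invariance, it has the form $\{x'\cdot x>c|y'|\}$, and $c$ is finite by the density estimates. Its curvature has the sign of $c$, so $c=0$. Thus $\partial F$ is smooth.

  The blow-down $F_\infty:=\bigcup_\lambda\lambda^{-1}F\subset C$ is a non-empty minimizing cone. Rotate $C$ until it stops containing $F_\infty$. In the last admissible position, the two boundaries touch at a unit vector. Both curvatures vanish there, so the two ordered sets coincide. It follows that $F_\infty=C$, and $\lambda^{-1}F\to C$ smoothly away from the origin.

  \emph{Step 3: Graph property.} The Jacobi field $\varphi_0:=-z\cdot\nu$ is non-negative, hence positive by the maximum principle. By invariance, the Jacobi field $\varphi:=-\nu\cdot e_1$ equals $g\,x_1/|x|$, where $g:=-\nu\cdot x/|x|$. By Step 2, $g>0$ outside a compact set. Suppose that $\min(g/\varphi_0)=-c\leq0$. Then $\varphi+c\varphi_0\geq0$ on $\{x_1\geq0\}$, with equality at a point $z$ where $x_1=|x|$. Let $K=K(z-z')$, and let $K^*<K$ be its value at the mirror image of $z'$ in $\{x_1=0\}$. Since $\varphi$ is odd and $\varphi_0$ is even in $x_1$,
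  \[
    0=\cj(\varphi+c\varphi_0)(z)=\int_{\partial F\cap\{x_1'>0\}}\big((\varphi+c\varphi_0)(K-K^*)+2c\varphi_0K^*\big)>0.
  \]
  This contradiction shows that $g>0$. Hence $F=E_{h_1}$ for a smooth radial $h_1$, and $\varphi_0>0$ means $Z>0$. Let $v:=h_1-r$. Then $v/r$ is strictly decreasing, $v>0$, and $[v]_\kappa=o(r)$ at infinity for each $\kappa$.

  \emph{Step 4: Expansion.} We have $\cm(r)=\cm(r+v)=0$. Hence, if $[v]\leq\varrho\omega$, Taylor's formula and Lemma~\ref{multi} give
  \begin{align}
    \label{eq:quad}
    [L_0v]_\alpha\lesssim r^{-s}\big(\omega^2+\omega\ct\omega+\ct(\omega^2)\big),\quad r\geq4.
  \end{align}
  Fix $\zeta\in(-\gamma,0)$. For $0<\eta<1$, let $M<\infty$ be the best constant in $[v]\leq M(\varrho^\zeta+\eta\varrho)$. In \eqref{eq:quad} we bound one factor $\omega$ in this way and the other by $o(1)$. For each $\eps>0$ we get, on $\R^m\setminus\{0\}$ and uniformly in $\eta$,
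  \[
    [L_0(\chi v)]_\alpha\leq(\eps M+c_\eps)\,r^{-\sigma}(r^\zeta+\eta r).
  \]
  Since $\chi v=G_+L_0(\chi v)$, it follows that $M\lesssim\eps M+c_\eps$. Letting $\eta\to0$ yields $[v]\lesssim\varrho^\zeta$.

  Next, a bound $[v]\lesssim\varrho^\zeta$ with $-\gamma^*<\zeta<0$ implies $[L_0(\chi v)]_\alpha\lesssim\varrho^{\zeta-1/2-\sigma}$, by \eqref{eq:quad}. Choosing $\zeta$ close to $-\gamma$, we infer from Lemma~\ref{mellin} that
  \[
    v=c_0r^{-\gamma}+O(r^{-\gamma-2\delta_0})\quad\text{for some }c_0\geq0\text{ and }\delta_0>0.
  \]
  If $c_0>0$, we dilate to get $c_0=1$. Then \eqref{eq:leaf} follows by interpolation with the derivative bounds of Step 3.

  Suppose that $c_0=0$. Repeating the last argument, we reach $[v]\lesssim\varrho^\zeta$ with some $\zeta\in(-\gamma^*,-\gc)$. Let $E^R:=E_{h_1-\chi_Rv}$, which coincides with $C$ outside a bounded set. Differentiating $P(\lambda E^R)-P(C)=\lambda^{N-s}(P(E^R)-P(C))$ at $\lambda=1$ gives
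  \[
    (N-s)\big(P(E^R)-P(C)\big)=\int_{\partial E^R}H_s[E^R]\,z\cdot\nu.
  \]
  By Lemma~\ref{multi}, the integrand is $O(\varrho^{2\zeta-\sigma})$ uniformly in $R$, and it tends to zero pointwise as $R\to\infty$. Since $\zeta<-\gc$, the majorant is integrable. So the left-hand side tends to zero, contrary to \eqref{eq:sm}.
\end{proof}

For $\ell>0$ we let $h_\ell:=\ell h_1(\cdot/\ell)$ and $L_\ell:=D\cm(h_\ell)$. Note that $L_1Z=0$ and $Z\sim(1+r)^{-\gamma}$.

\section{The linearized flow}
\label{s:linear}

Fix $k>(1+\gamma)/\sigma$. Choose $\mu\in(1,\sigma)$ such that $q:=\mu+\gamma<k\sigma$, and note that $q>\sigma$. Then choose $\delta>0$ sufficiently small and put $\delta_1:=(1+\gamma)\delta$. In particular, $\delta<1/3$, $2\delta_1<\delta_0\wedge1$, and $-\gamma-\delta_1\in\mathcal I_-$. For $-2\leq t<0$ and $0\leq j\leq k$, we define
\begin{gather*}
  p_j(r,t):=\big(|t|+(r\wedge1)^\sigma\big)^{k-j}+(r\wedge1)^q,\\
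  b(t):=|t|^{k/q},\qquad w(r):=r^{\mu-1}\wedge r^{-1-\gamma}.
\end{gather*}
We will use that $b^\sigma\lesssim|t|$ and that $p_j\sim|t|^{k-j}$ for $r\lesssim b$. By convexity, $p_ip_j\leq p_0p_{i+j}$. All functions in this section are radial, and estimates involving $j$ are meant for all $0\leq j\leq k$ unless stated otherwise. The $k$-th time derivatives are only required to be measurable in $t$.

\subsection{The flow on the cone}

In this subsection $\varrho=r$. Let $g:=r^{-\gamma-\sigma}w^\delta$.

\begin{lemma}
  \label{heat}
  Let $[f]_\alpha\leq g$ and let $f$ vanish for $t\leq t_0$. Then $(\partial_t-L_0)\psi=f$ has a unique solution $\psi=Sf$ that vanishes for $t\leq t_0$ and satisfies $[\psi]\lesssim r^{-\gamma}$. The constant does not depend on $t_0$. The comparison principle holds for functions that are $O(r^{-\gamma})$.
\end{lemma}

\begin{proof}
  By Lemma~\ref{mellin}, $G_-g$ is $O(r^{-\gamma-\delta_1})$ and equals $G_+g+cr^{-\gamma}$. Thus it is $O(r^{-\gamma})$. Adding a large multiple of $r^{-\gamma}$ to $-G_-g$, we get a function $B\sim r^{-\gamma}$ with $L_0B=-g$.

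  Let $\beta_n:=r^\sigma\big((n\wedge r^{-\sigma})\vee n^{-1}\big)$. In the variable $\log r$ and for the unknown $r^\gamma\psi$, the equation $\partial_t\psi=\beta_n(L_0\psi+f)$ is uniformly parabolic on $\R$. It is therefore solvable (see Appendix~\ref{a:aux}), and $|\psi|\leq B$. Lemma~\ref{schauder} allows us to let $n\to\infty$.

  Finally, $\Phi(-\gamma-\delta_1)<0$, so $e^{\lambda t}(r^{-\gamma-\delta_1}+r^{-\gamma+\delta_1})$ is a supersolution for large $\lambda$. It dominates $r^{-\gamma}$ at zero and at infinity, which gives comparison and uniqueness.
\end{proof}

If $[\partial_t^jf]_\alpha\lesssim g$ for $j\leq n$, then $\partial_t^j\psi=S\partial_t^jf$ for these $j$. Lemma~\ref{mellin} then yields
\begin{align}
  \label{eq:tip}
  \partial_t^j\psi=a^{(j)}(t)\,r^{-\gamma}+G_+\big(\partial_t^{j+1}\psi-\partial_t^jf\big),\quad j<n,
\end{align}
where $a(t):=\lim_{r\to0}r^\gamma\psi(r,t)$. We call $a$ the \emph{vertex coefficient} of $\psi$.

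Let $\mathcal S$ be the space of all $Sf$, where $f$ is supported in a compact time interval within $(-\infty,-2)$ and $[\partial_t^jf]_\alpha\lesssim g$ for every $j\geq0$. Its elements are defined for all $t\in\R$ and solve $\partial_t\psi=L_0\psi$ for $t\geq-2$.

\begin{lemma}
  \label{jets}
  The map $\mathcal S\ni\psi\mapsto(a(0),\dots,a^{(k)}(0))\in\R^{k+1}$ is onto.
\end{lemma}

\begin{proof}
  The space $\mathcal S$ is preserved by $\psi\mapsto\psi(\lambda^{-1/\sigma}r,\lambda^{-1}t)$ for $\lambda\geq1$. Hence the range is spanned by coordinate vectors. If the map is not onto, there is $j$ such that $a^{(j)}(0)=0$ for all $\psi\in\mathcal S$. Translating in time, we see that every vertex coefficient is a polynomial on $[0,\infty)$.

  Let $\psi_0:=(1-\chi)r^{-\gamma}$. Then $L_0\psi_0$ is bounded, and it is positive wherever $\psi_0$ vanishes. So $L_0\psi_0\geq-\lambda\psi_0$ for some $\lambda>0$. Take $f=\eta(t)\psi_0$ with $0\leq\eta\in C_c^\infty(-4,-3)$ and $\eta\neq0$. By comparison,
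  \[
    Sf\geq\psi_0\int_{-\infty}^te^{-\lambda(t-t')}\eta(t')\,dt',
  \]
  so $a>0$ on $[0,\infty)$. Lemma~\ref{heat}, applied to $\int_{-\infty}^tf$, shows that $\int_0^\infty a<\infty$. Thus $a$ is not a polynomial.
\end{proof}

\begin{proposition}
  \label{outer}
  \textup{(1)} Let $f$ be defined for $-2\leq t<0$, vanish near $t=-2$, and satisfy $[\partial_t^jf]_\alpha\leq p_jg$. Then $(\partial_t-L_0)\psi=f$ has a solution, linear in $f$, with
  \begin{align}
    \label{eq:outer}
    [\partial_t^j\psi]\lesssim p_j\,r^{-\gamma}.
  \end{align}
  \textup{(2)} There is $\Psi\in\mathcal S$ whose vertex coefficient $a$ is $|t|^k$ times a smooth positive function on $[-2,0]$, with $-a'\sim|t|^{k-1}$, and for which $\Psi^*:=\Psi-a(t)r^{-\gamma}$ satisfies
  \begin{align}
    \label{eq:psistar}
    [\partial_t^j\Psi^*]\lesssim p_j\,r^{-\gamma}\,(1\wedge r/b)^{\delta_1}.
  \end{align}
\end{proposition}

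\begin{proof}
  (1) We subtract from $Sf$ a combination of $k$ fixed elements of $\mathcal S$, so that $a^{(j)}(0)=0$ for $j<k$. The resulting $\psi$ satisfies $[\partial_t^j\psi]\lesssim r^{-\gamma}$. For $j<k$, let $\psi_j$ and $f_j$ be the limits of $\partial_t^j\psi$ and $\partial_t^jf$ as $t\nearrow0$. Let $\psi_k:=L_0\psi_{k-1}+f_{k-1}$, so that $[\psi_k]_\alpha\lesssim r^{-\gamma}$. By \eqref{eq:tip},
  \[
    \psi_j=G_+(\psi_{j+1}-f_j),\quad j<k.
  \]
  Put $q_j:=((k-j)\sigma)\wedge q$. For $j<k$ we have $q_j-\gamma\in\mathcal I_+$ and $\sigma\leq q_j\leq q_{j+1}+\sigma$. Also, $[f_j]_\alpha\lesssim r^{q_j-\gamma-\sigma}$. By Lemma~\ref{mellin} and downward induction,
  \[
    [\psi_j]\lesssim r^{-\gamma}(r\wedge1)^{q_j},\quad j<k.
  \]
  Now \eqref{eq:outer} follows from Taylor's formula at $t=0$, because $|t|^i(r\wedge1)^{q_{j+i}}\lesssim p_j$ for $0\leq i\leq k-j$.

  (2) Lemma~\ref{jets} gives $\Psi$ with $a=|t|^k+O(|t|^{k+1})$. After a parabolic dilation and multiplication by a constant, $a$ has the stated properties. The proof of (1) gives \eqref{eq:outer} for $\Psi$, and this bound also holds for $j=k+1$ if we put $p_{k+1}:=1$. This proves \eqref{eq:psistar} for $r\geq b$. For $r\leq b$ we use $\partial_t^j\Psi^*=G_+\partial_t^{j+1}\Psi$, Lemma~\ref{mellin} with $\zeta=\delta_1-\gamma$ and $\zeta=\mu$, and
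  \[
    r^\sigma p_{j+1}\lesssim|t|^{k-j}\big((r/b)^{\delta_1}+(r/b)^q\big),\quad r>0.
  \]
  The last inequality follows from $b^\sigma\lesssim|t|$ if $r\leq b$, and from $r^\sigma p_{j+1}\lesssim(1\vee r)^\sigma p_j$ and $\sigma<q$ if $r\geq b$.
\end{proof}

\subsection{The flow on a shrinking leaf}

Let $a$ be as in Proposition~\ref{outer}(2). For small $\eps>0$, we define
\[
  \ell(t):=(\eps a(t))^{\frac1{1+\gamma}},\qquad\varrho:=r+\ell(t),\qquad\omega_j:=\eps\,p_j(\varrho,t)\,\varrho^{-1-\gamma},\qquad\omega:=\omega_0.
\]
Until the end of the construction, constants do not depend on $\eps$. We have $(\ell/b)^{1+\gamma}\sim\eps b^{\mu-1}\lesssim\eps$ and
\begin{align}
  \label{eq:omega}
  \omega\sim(\ell/\varrho)^{1+\gamma}+\eps w(\varrho)\lesssim1,\qquad\omega_i\omega_j\leq\omega\,\omega_{i+j}.
\end{align}
The first summand in \eqref{eq:omega} dominates for $r\lesssim b$ and the second for $r\gtrsim b$. For small $\delta$, the weights $\omega_j$, $\omega_j\omega^{\pm\delta}$, and $\omega_jw(\varrho)^\delta$ are tame. By \eqref{eq:leaf},
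\begin{align}
  \label{eq:hl}
  [\partial_t^j(h_\ell-r)]\lesssim|t|^{-j}\ell^{1+\gamma}\varrho^{-\gamma}\lesssim\varrho\,\omega_j,
\end{align}
where, for $j=0$, we only claim the pointwise bound if $r<\ell$. We use the norms
\begin{gather*}
  \|u\|_X:=\max_j\sup\frac{[\partial_t^ju]}{\varrho\,\omega_j},\qquad
  \|u\|_{X'}:=\max_j\sup\frac{[\partial_t^ju]}{\varrho\,\omega_j\,\omega^{-\delta}},\\
  \|f\|_Y:=\max_j\sup\frac{[\partial_t^jf]_\alpha}{\varrho^{-s}\omega_j\,\omega^\delta},
\end{gather*}
with suprema over $\R^m\times[-2,0)$. Clearly, $\|u\|_{X'}\lesssim\|u\|_X$. Fix a smooth function $\eta(t)$ that vanishes near $-2$ and equals $1$ for $t\geq-1$.

\begin{theorem}
  \label{inverse}
  There are linear operators $T:Y\to X$ and $\mathcal R:Y\to Y$ such that
  \[
    (\partial_t-L_\ell)Tf=\eta f+\mathcal Rf,\qquad\|T\|\lesssim1,\qquad\|\mathcal R\|\lesssim\eps^\delta.
  \]
\end{theorem}

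The proof takes three lemmas. We first record the consequences of Lemma~\ref{multi}. Let $\cn(v):=\cm(h_\ell+v)-L_\ell v$.

\begin{lemma}
  \label{nonlinear}
  \textup{(1)} Let $\beta$ be one of $\omega^{\pm\delta}$ and $w(\varrho)^\delta$. If $[\partial_t^ju]\leq\varrho\,\omega_j\beta$, then $[\partial_t^jL_\ell u]_\alpha\lesssim\varrho^{-s}\omega_j\beta$.
  \\
  \textup{(2)} If $v$ and $v'$ are small in $X'$, then
  \[
    \|\cn(v)-\cn(v')\|_Y\lesssim(\|v\|_{X'}+\|v'\|_{X'})\|v-v'\|_{X'}.
  \]
\end{lemma}

\begin{proof}
  We have $\cn(v)=\int_0^1(1-\vartheta)D^2\cm(h_\ell+\vartheta v)(v,v)\,d\vartheta$, and $h_\ell+\vartheta v$ is regular everywhere. Time derivatives and differences produce terms $D^n\cm(\phi_1,\dots,\phi_n)$ with $n\geq2$, where $\phi_i$ has the weight $\varrho\,\omega_{j_i}\omega^{-\delta}$ and $\sum j_i=j$. By \eqref{eq:omega} and $\delta<1/3$, a product of two or more factors $\omega_{j_i}\omega^{-\delta}$ is $O(\omega_{j'}\omega^\delta)$, where $j'$ is the sum of their indices. This weight is tame, and so is a single factor. Hence each term in Lemma~\ref{multi} is $O(\varrho^{-s}\omega_j\omega^\delta)$. This proves (2). The proof of (1) is the same, using \eqref{eq:hl}.
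\end{proof}

The next lemma transfers solutions from the cone to the leaf.

\begin{lemma}
  \label{transplant}
  Suppose that $[\partial_t^j\psi]\leq\eps\,p_j(r,t)\,r^{-\gamma}\omega^{-\delta}$, with the local norms taken at the scale $r$. Then $\|\chi_\ell\psi\|_{X'}\lesssim1$ and
  \[
    \big\|(\partial_t-L_\ell)(\chi_\ell\psi)-\chi_\ell(\partial_t-L_0)\psi\big\|_Y\lesssim1.
  \]
\end{lemma}

\begin{proof}
  The first claim holds because $\partial_t^i\chi_\ell=O(|t|^{-i})$ is supported where $r\sim\ell$, for $i\geq1$. The function in the second claim equals $\psi\,\partial_t\chi_\ell-L_\ell(\chi_\ell\psi)+\chi_\ell L_0\psi$. For $r\leq8\ell$ we have $\omega\sim1$ and $|t|^{-1}\lesssim\varrho^{-\sigma}$, and each of the three terms satisfies the bound separately. For $r\geq4\ell$, the function equals
  \[
    -\int_0^1D^2\cm\big(r+\vartheta(h_\ell-r)\big)(h_\ell-r,\chi_\ell\psi)\,d\vartheta+L_0((1-\chi_\ell)\psi).
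  \]
  The integral is estimated as in Lemma~\ref{nonlinear}(2). The last term only involves the values of $\psi$ for $r\leq2\ell$. Its $j$-th time derivative has local norm
  \[
    \lesssim\eps|t|^{k-j}\ell^{N-1-\gamma}r^{-N-s}\lesssim\varrho^{-s}\omega_j(\ell/\varrho)^{N-1-\gamma}\lesssim\varrho^{-s}\omega_j\omega^\delta.\qedhere
  \]
\end{proof}

Near the tip of the leaf, we solve a damped equation.

\begin{lemma}
  \label{inner}
  Let $\Lambda$ be sufficiently large. If $f$ vanishes near $t=-2$ and $[\partial_t^jf]_\alpha\leq|t|^{k-j}\ell^{\delta_1}\varrho^{-\gamma-\delta_1-\sigma}$, then the solution of $(\partial_t-L_\ell+\Lambda/|t|)\phi=f$ with zero initial data satisfies
  \[
    [\partial_t^j\phi]\lesssim|t|^{k-j}\ell^{\delta_1}\varrho^{-\gamma-\delta_1}.
  \]
\end{lemma}

\begin{proof}
  Let $U:=(1+r^2)^{-(\gamma+\delta_1)/2}$. By Lemma~\ref{multi} and \eqref{eq:leaf},
  \[
    L_1U=\big(\Phi(-\gamma-\delta_1)+o(1)\big)r^{-\gamma-\delta_1-\sigma},\quad r\to\infty.
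  \]
  So $L_1U\lesssim-r^{-\gamma-\delta_1-\sigma}$ for $r\geq R_0$, say. Let $\Theta:=Z\wedge(cU)$, with $c$ so large that $cU>Z$ for $r\leq R_0$. Where $\Theta=cU$, we have $L_1\Theta\leq cL_1U$. On the bounded set where $\Theta=Z$, we have $L_1\Theta\leq L_1(\Theta-Z)$, which is bounded above by a negative constant. Thus, in the viscosity sense,
  \[
    -L_1\Theta\gtrsim(1+r)^{-\sigma}\Theta,\qquad\Theta\sim(1+r)^{-\gamma-\delta_1}.
  \]
  Let $B_j:=|t|^{k-j-\Lambda}\ell^{-\gamma}\Theta(y/\ell)$. Since $|\ell'|\lesssim\ell/|t|$ and $r|\nabla\Theta|\lesssim\Theta$, the function $B_j$ increases in $t$ if $\Lambda$ is large. Hence $(\partial_t-L_\ell)B_j\gtrsim\varrho^{-\sigma}B_j$.

  The function $\tilde\phi:=|t|^{-\Lambda}\phi$ solves $(\partial_t-L_\ell)\tilde\phi=|t|^{-\Lambda}f$. Suppose that $[\partial_t^i\tilde\phi]\lesssim B_i$ for $i<j$. We differentiate the equation $j$ times, which is justified by difference quotients. By Lemma~\ref{multi} and $[\partial_t^ih_\ell]\lesssim|t|^{-i}\varrho$, we get $[(\partial_t-L_\ell)\partial_t^j\tilde\phi]_\alpha\lesssim\varrho^{-\sigma}B_j$. So $|\partial_t^j\tilde\phi|\lesssim B_j$ by comparison. Since $k/(1+\gamma)>1/\sigma$, the scale $\varrho(y,t)$ changes by a bounded factor over a backward time interval of length $\varrho^\sigma$. As $B_j$ increases in $t$, Lemma~\ref{schauder} gives $[\partial_t^j\tilde\phi]\lesssim B_j$.
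\end{proof}

\begin{proof}[Proof of Theorem~\ref{inverse}]
  Let $\|f\|_Y\leq1$ and $f_1:=\eta(1-\chi_b)f$. By \eqref{eq:omega}, Lemma~\ref{inner} applies to $f_1$ and gives $\phi$ with
  \[
    [\partial_t^j\phi]\lesssim\eps|t|^{k-j}\varrho^{-\gamma}(\ell/\varrho)^{\delta_1}\lesssim\varrho\,\omega_j\omega^\delta.
  \]
  Let $u_1:=(1-\chi_b)\phi$ and $f_2:=\eta f-(\partial_t-L_\ell)u_1$. Then
  \[
    f_2=\eta\big(1-(1-\chi_b)^2\big)f+\chi_bL_\ell\phi-L_\ell(\chi_b\phi)+\Big(\frac{\Lambda(1-\chi_b)}{|t|}+\partial_t\chi_b\Big)\phi.
  \]
  We claim that
  \begin{align}
    \label{eq:f2}
    [\partial_t^jf_2]_\alpha\lesssim\varrho^{-s}\omega_j\,(\eps w(\varrho))^\delta.
  \end{align}
  The first two terms and $\chi_b\phi$ are supported in $r\geq b$, where $\omega\sim\eps w(\varrho)$. Thus Lemma~\ref{nonlinear}(1) handles the first three terms. The last term is supported in $r\leq2b$, where
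  \[
    \frac{\varrho^\sigma}{|t|}\Big(\frac\ell\varrho\Big)^{\delta_1}\lesssim\Big(\frac\varrho b\Big)^{\sigma-\delta_1}(\eps b^{\mu-1})^\delta\lesssim(\eps\varrho^{\mu-1})^\delta.
  \]
  This proves \eqref{eq:f2}. The right-hand side of \eqref{eq:f2} is $O(\eps^{1+\delta}p_j(r,t)g(r))$. Proposition~\ref{outer}(1) therefore gives $\psi$ with $(\partial_t-L_0)\psi=f_2$ and $[\partial_t^j\psi]\lesssim\eps^{1+\delta}p_jr^{-\gamma}$.

  We put $Tf:=u_1+\chi_\ell\psi$. Then $\|Tf\|_X\lesssim1$ and
  \[
    \mathcal Rf=(\partial_t-L_\ell)(\chi_\ell\psi)-\chi_\ell(\partial_t-L_0)\psi-(1-\chi_\ell)f_2.
  \]
  This is $O(\eps^\delta)$ in $Y$ by Lemma~\ref{transplant} and \eqref{eq:f2}, since $\omega\sim1$ on the support of $1-\chi_\ell$.
\end{proof}

\section{Proof of Theorem~\ref{main}}
\label{s:proof}

The first assertion is Proposition~\ref{strict}. We now construct the flow.

\emph{Step 1: An approximate solution.} Let $R:=h_\ell-r-\eps a(t)r^{-\gamma}$. By \eqref{eq:leaf},
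\begin{align}
  \label{eq:R}
  [\partial_t^jR]\lesssim\eps|t|^{k-j}r^{-\gamma}(\ell/r)^{2\delta_1},\quad r\geq\ell,\ j\leq k+1.
\end{align}
We define
\[
  v^*:=\eps\chi_\ell\Psi^*-\chi_bR,\qquad\mathcal E:=\partial_t(h_\ell+v^*)-L_\ell v^*,
\]
so that $h_\ell+v^*=r+\eps\Psi$ for $r\geq2b$. We claim that
\begin{align}
  \label{eq:error}
  \|v^*\|_X\lesssim1,\qquad\|v^*\|_{X'}+\|\mathcal E\|_Y\lesssim\eps^\delta.
\end{align}
By \eqref{eq:omega}, $(1\wedge r/b)^{\delta_1}\lesssim\eps^\delta\omega^{-\delta}$. So \eqref{eq:psistar} shows that Lemma~\ref{transplant} applies to a constant multiple of $\eps^{1-\delta}\Psi^*$. By \eqref{eq:R}, $[\partial_t^j(\chi_bR)]\lesssim\eps^\delta\varrho\,\omega_j\omega^\delta$. These facts give the bounds for $v^*$, and $\|L_\ell(\chi_bR)\|_Y\lesssim\eps^\delta$.

Since $(\partial_t-L_0)\Psi^*=-a'r^{-\gamma}$, we conclude that, up to an error $O(\eps^\delta)$ in $Y$, the function $\mathcal E$ equals
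\[
  \partial_th_\ell-\eps a'\chi_\ell r^{-\gamma}-\partial_t(\chi_bR).
\]
This vanishes for $r\geq2b$. For $r\leq2b$, its $j$-th time derivative has local norm $O(\eps|t|^{k-j-1}\varrho^{-\gamma}(\ell/\varrho)^{2\delta_1})$. Dividing by $\varrho^{-s}\omega_j\omega^\delta$ leaves
\[
  |t|^{-1}\varrho^\sigma(\ell/\varrho)^{\delta_1}\lesssim(\ell/b)^{\delta_1}\lesssim\eps^\delta,
\]
which proves \eqref{eq:error}.

\emph{Step 2: The exact solution.} By Theorem~\ref{inverse}, Lemma~\ref{nonlinear}(2), and \eqref{eq:error}, the map
\[
  f\mapsto-\mathcal Rf-\mathcal E+\cn(v^*+Tf)
\]
is a contraction of a ball of radius $O(\eps^\delta)$ in $Y$, provided $\eps$ is small. Let $f$ be its fixed point, and put
\[
  u:=Tf,\qquad h:=h_\ell+v^*+u.
\]
For $t\geq-1$ we have $(\partial_t-L_\ell)u=-\mathcal E+\cn(v^*+u)$, which is \eqref{eq:profile}. Moreover, $\|u\|_X\lesssim\eps^\delta$, $h\sim\varrho$, and $[h]\lesssim\varrho$. We now fix a small $\eps$.

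Since $\cm$ commutes with translations in $y$, the difference quotients of $h$ solve linearized equations. Lemma~\ref{schauder}, on cylinders of size $\varrho\wedge1$, gives $|\nabla^2h|\lesssim1+\varrho^{-1}$ for $t\geq-\frac12$. Repeated differentiation in $y$, together with Lemmas~\ref{multi} and~\ref{schauder}, shows that $h$ is smooth in $y$ for $-1<t<0$. By the equation, it is then also smooth in $t$.

\emph{Step 3: Properties \textup{(1)--(3)}.} We have $|A|\lesssim|\nabla^2h|+1/h$ and $|z|\sim\varrho$ on $\partial E_t$. At $y=0$, there are $m-1$ principal curvatures of absolute value $1/h(0,t)\sim1/\ell$. This proves (1).

Next, $|H_s|\sim|\partial_th|\lesssim\varrho\,\omega_1$. If $\varrho\geq1$, this is bounded. If $\varrho\leq1$, then
\[
  \varrho\,\omega_1\lesssim|t|^{k-1}\varrho^{-\gamma}+\varrho^{(k-1)\sigma-\gamma}+1\lesssim|t|^{k-1}\ell^{-\gamma}+1\sim\ell/|t|+1,
\]
where we used $\ell\leq\varrho$ and $\ell^\sigma\lesssim|t|$. At $y=0$, the function $v^*$ vanishes, $|\partial_th_\ell|\sim\ell/|t|$, and $|\partial_tu|\lesssim\eps^\delta\ell/|t|$. This proves (2). Part (3) follows from $|h-r|\lesssim\varrho\,\omega$ and \eqref{eq:omega}.

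\emph{Step 4: Property \textup{(4)}.} Along any sequence $t\nearrow0$, a subsequence of $\ell^{-1}h(\ell\,\cdot,t)$ converges locally in $C^2$ to some $h_\infty$. By (2), $\ell^sH_s\to0$ uniformly, so $\cm(h_\infty)=0$. Since $b/\ell\to\infty$, the contribution of $v^*$ disappears in the limit by \eqref{eq:psistar}. Hence $[h_\infty-h_1]\lesssim\eps^\delta(1+r)^{-\gamma}$. As in Step 4 of the proof of Proposition~\ref{leaf}, it follows that $h_\infty=r+(\lambda_0^{1+\gamma}+o(1))r^{-\gamma}$ for some $\lambda_0\sim1$.

The functions $h_\lambda-r\sim\lambda^{1+\gamma}(r+\lambda)^{-\gamma}$ increase in $\lambda$. So $h_\lambda>h_\infty$ for large $\lambda$ and $h_\lambda<h_\infty$ for small $\lambda$. As we move $\lambda$ towards $\lambda_0$ from either side, contact at infinity is excluded by the expansions, and contact at a finite point by the maximum principle. Thus $h_\infty=h_{\lambda_0}$. After dividing by $h(0,t)$ instead of $\ell$, every limit is the dilate of $h_1$ that takes the value $1$ at $y=0$. This proves (4).
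\qed

\appendix

\section{Proofs of auxiliary statements}
\label{a:aux}

\subsection{Proof of Lemma~\ref{multi}}

By scaling, let $\varrho=1$ at the given point. The factor $\sqrt{1+|\nabla h|^2}$ depends smoothly on $h$ in the relevant norms, so we only consider $H_s$. Integrating first in $x'$, we get
\begin{gather*}
  H_s[E_h](y)=\mathrm{p.v.}\int_{\R^m}\mathcal H\big(h(y),h(y'),|y-y'|\big)\,dy',\\
  \mathcal H(u,u',\rho):=\int_{\R^m}\sgn(u'-|x'|)\,K(ue_1-x',\rho e_1)\,dx'.
\end{gather*}
We split the integral over $y'$ with a smooth radial cutoff $\beta(y'-y)$, supported in a small ball and equal to $1$ near its center.

In the far part, $\rho\sim1+\varrho'$. Since
\[
  \partial_{u'}\mathcal H=2u'^{m-1}\int_{\mathbb S^{m-1}}K(ue_1-u'\vartheta,\rho e_1)\,d\vartheta,
\]
any derivative of $\mathcal H$ that involves $\partial_{u'}$ exactly $i\geq1$ times is $O(\varrho'^{m-i}(1+\varrho')^{-N-s})$. The other derivatives are $O(\rho^{-m-s})$. This gives the asserted bound for the far part, $J$ being the set of those $\phi_i$ that are evaluated at $y'$.

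In the near part, we write $\mathcal H=\rho^{-m-s}F((u'-u)/\rho,\rho/u)$, where
\[
  F(p,\kappa):=\int_{\R^m}\sgn\Big(p-\frac{|e_1+\kappa\xi|-1}{\kappa}\Big)K(\xi,e_1)\,d\xi.
\]
The function $F(\cdot,0)$ is smooth and odd, with positive derivative. For bounded $p$ and small $\kappa$,
\begin{align}
  \label{eq:F}
  \big|\partial_p^i(\kappa\partial_\kappa)^j\big(F(p,\kappa)-F(p,0)\big)\big|\lesssim\kappa,\quad i,j\geq0.
\end{align}
Indeed, insert a smooth cutoff in $\kappa\xi$. Where $|\kappa\xi|\leq1/2$, take $(|e_1+\kappa\xi|-1)/\kappa$ as the new first coordinate. This changes the density $K(\xi,e_1)$ and its derivatives by $O(\kappa(1+|\xi|)^{1-N-s})$. The remaining part of the integral is $\kappa^{m+s}$ times a smooth function of $(\kappa p,\kappa)$.

The near part equals $\int\beta(\xi)|\xi|^{-m-s}\Sigma(y,\xi)\,d\xi$, where
\[
  \Sigma(y,\xi):=\frac12\sum_\pm F\Big(\frac{h(y\pm\xi)-h(y)}{|\xi|},\frac{|\xi|}{h(y)}\Big).
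\]
By the oddness of $F(\cdot,0)$, \eqref{eq:F}, and $h\in C^{1,s+\alpha}$,
\[
  |\Sigma(y,\xi)|\lesssim|\xi|^{s+\alpha},\qquad|\Sigma(y_1,\xi)-\Sigma(y_2,\xi)|\lesssim|y_1-y_2|^{s+\alpha}.
\]
We use the first bound for $|\xi|\leq|y_1-y_2|$ and the second otherwise, and find that the near part is bounded in $C^\alpha$. Its derivatives with respect to $h$ have the same structure. They contain difference quotients of the $\phi_i$ and factors $\phi_i(y)/h(y)$, and their leading part as $\xi\to0$ is again odd in $\xi$. Hence they obey the same two bounds, multiplied by $\prod_i\omega_i(y)$.
\qed

\subsection{Proof of Lemma~\ref{schauder}}

We use the following theorem of Mikulevi\v{c}ius and Pragarauskas \cite{MP}. Let $c(t,y,\xi)$ be measurable, bounded above and below by positive constants, and $\alpha$-H\"older in $y$, uniformly in $(t,\xi)$. Consider
\[
  \mathcal A\phi:=\int\big(\phi(y+\xi)-\phi(y)-\xi\cdot\nabla\phi(y)\big)\frac{c(t,y,\xi)}{|\xi|^{m+\sigma}}\,d\xi.
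\]
Then, on a bounded time interval and for $f\in L^\infty_tC^\alpha$, the problem $\partial_t\phi=\mathcal A\phi+f$ with zero initial data has a unique solution in $L_t^\infty C^{\sigma+\alpha}$, whose norm is bounded by a multiple of that of $f$. The same holds in every dimension, and lower order terms may be added.

By the preceding proof, after scaling, $D\cm(h)$ is locally the sum of three operators: one of the form $\mathcal A$, a first order differential operator with $C^\alpha$ coefficients, and a non-singular integral operator. The last one maps a function bounded by $\varrho\omega$ to a function whose local $C^\alpha$ norm is $O(\varrho^{-s}\ct\omega)$. We apply the theorem to $\phi$ multiplied by cutoffs in space and time. The commutators are of lower order and are absorbed by interpolation in the usual way. This proves the lemma. The argument applies equally on smaller cylinders and to averages of the operators $D\cm(h)$. The same theorem provides the solutions used in Lemmas~\ref{heat} and~\ref{inner}, on compact time intervals.
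\qed

\end{document}
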